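\documentclass[12pt,oneside,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1 (#2).}}

\begin{document}
\title{Open Quasiregularly Elliptic Manifolds with Infinite Betti Numbers:
Telescopes, Whitehead Products, and Branched Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study open manifolds that receive a nonconstant $K$-quasiregular map from
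$\R^n$. The Rickman--Picard theorem bounds the number of their ends in terms
of $n$ and $K$, and the Bonk--Heinonen theorem bounds all Betti numbers when
the target is closed. We show that no bound on the Betti numbers holds for
open targets. In every sufficiently large dimension, we construct a complete,
simply connected, one-ended, quasiregularly elliptic manifold with an infinite
Betti number. It is the universal cover of a quasiregularly elliptic manifold
of finite volume and finite topological type.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $N$ be a connected, oriented Riemannian $n$-manifold. A continuous map
$F\colon\R^n\to N$ of class $W^{1,n}_{\mathrm{loc}}$ is
\emph{$K$-quasiregular} if $|DF|^n\le K\det DF$ almost everywhere. If a
nonconstant such map exists, then $N$ is \emph{($K$-)quasiregularly elliptic}.

Two finiteness theorems restrict the topology of these manifolds.
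Rickman~\cite{Ri80} proves that a nonconstant $K$-quasiregular map
$\R^n\to S^n$ omits at most $C(n,K)$ points. Holopainen and
Rickman~\cite{HR92,HR98} extend this to a bound on the number of ends of the
target, whatever its metric. The dependence on $K$ is necessary, by
constructions of Rickman~\cite{Ri85} and Drasin and Pankka~\cite{DP}. For
closed targets, Bonk and Heinonen~\cite{BH} prove that
$\dim H^*(N;\R)\le C(n,K)$. Prywes~\cite{Pr} obtains the sharp bound $2^n$,
and Heikkil\"a and Pankka~\cite{HP} embed $H^*(N;\R)$ in the exterior algebra
of $\R^n$.

An oriented manifold with $q$ ends has $b_{n-1}\ge q-1$. The two theorems
therefore have a natural common generalization.

\begin{question}\label{q:main}
Is there a constant $C(n,K)$ such that $\dim H^*(N;\R)\le C(n,K)$ for every
$K$-quasiregularly elliptic $n$-manifold $N$, closed or open?
\end{question}

The bound holds in degree one: Pankka and Rajala~\cite{PR} show that finitely
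generated subgroups of $\pi_1(N)$ have polynomial growth of order at most $n$
in the open case as well. Further results on open targets appear
in~\cite{PRW}, and Manin and Prywes~\cite{MP} survey the known obstructions
and examples. To our knowledge, Question~\ref{q:main} has remained open in the
intermediate degrees, even with ``bounded'' replaced by ``finite''. We answer
it negatively.

\begin{theoremA}\label{thm:A}
Let $n\ge10^8$ and $k=\lfloor(n-3)/2\rfloor$. There is a complete, simply
connected, one-ended, quasiregularly elliptic Riemannian $n$-manifold $N$ with
\[
 H_k(N;\Z)\cong\bigoplus_{v\in\Z}\Z[\tfrac12].
\]
In particular, $\dim H^k(N;\R)=\infty$.
\end{theoremA}

We make no attempt to optimize the dimension. The example is periodic, which
gives the following consequence.

\begin{corollaryA}\label{cor:B}
For $n\ge10^8$, the interior of some compact $n$-manifold with fundamental
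group $\Z^2$ carries a complete quasiregularly elliptic metric of finite
volume, although its universal cover has an infinite Betti number.
\end{corollaryA}

The proof has a homotopical, a metric, and a piecewise linear (PL) part. The
manifold $N$ contains infinitely many parallel tubes with cross-section a
punctured $S^k\times S^{k'}$, where $k+k'=n-1$. Each sheet that covers a tube
leaves a Whitehead product $[z,y]$ on its boundary. We collect these classes
along a binary tree, so that $2^h[z,y]$ must be carried at height $h$. The
tubes are built so that a unit translation along them doubles $z$. Hence
$2^h[z,y]$ has a representative of bounded complexity. The price is that it is
supported near two linked polyhedra, of dimension about $n/2$, whose images
are at distance $h$ in $N$.

A quasiregular map cannot be degenerate near these polyhedra, so further
sheets must pass close to each of their points. We arrange this at all scales
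with a random snowflake construction and the Lov\'asz local lemma. The result
is a PL map that is orientation preserving or degenerate on each simplex, and
has nondegenerate sheets everywhere. Finally, we deform it to a branched cover
with bounded distortion, by cutting and pasting and then restoring the
topology of the domain by surgery.

Several ingredients come from earlier work. The distortion of Whitehead
products is a theme of Gromov~\cite[Chapter~7]{Gr}. The folding maps of
spheres go back to Alexander~\cite{Al}, and are maps of Latt\`es type in the
sense of Mayer~\cite{Ma}. Snowflake embeddings are due to Assouad~\cite{As},
and Naor and Neiman~\cite{NN} construct them with the local lemma. Modifying
branch sets by surgery is classical in low dimensions~\cite{BE,Ed}, and spare
sheets are used to build quasiregular maps in~\cite{Ri85,DP,PW}.

\paragraph*{Organization of the Paper.}
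Section~\ref{sec:target} defines $N$. Section~\ref{sec:model} constructs a
model map on an abstract manifold, and Section~\ref{sec:place} transfers it
to $\R^n$. Section~\ref{sec:folds} converts the resulting map into a branched
cover and proves Theorem~\ref{thm:A}.

\section{The target manifold}\label{sec:target}
Fix $n\ge10^8$ and set
\[
 k=\Big\lfloor\frac{n-3}2\Big\rfloor,\qquad k'=n-1-k,\qquad m=10^4,\qquad
 \beta=\Big\lceil\frac{0.6\,n}{m}\Big\rceil .
\]
Let $\Lambda$ be a large power of $2^{n-3}$, to be fixed in
Section~\ref{sec:place}. Define the integers $\lambda=\Lambda^\beta$,
$b=\lambda^m$ and $\mu=b^{1/(n-3)}$. Then
\begin{equation}\label{eq:const}
 \Lambda^{0.6n}\le\lambda^m\le\lambda^{m+2}\le\Lambda^{0.61n},\qquad
 \Lambda^{10}\le\lambda,\qquad \lambda^{30}\le\Lambda^{n/100},\qquad
 k\ge0.49\,n .
\end{equation}
Constants $C,c>0$ may depend on $\Lambda$. Constants written $C_*$ depend only
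on $n$. For standard PL topology we refer to~\cite{RS}.

\subsection{Handles and telescopes}
Let $I=[0,1]$. We denote the double of a manifold $X$ by $\mathrm DX$, and its
points by $(x,\pm)$. Put
\[
 V_0=\R^2\times[-1,\infty)\times I^{n-4}.
\]
The first two coordinates $\pi=(t,v)$ form the \emph{label}, and the third
coordinate $s$ is the \emph{depth}. For each $(t,v)\in\Z^2$, attach a trivial
$k$-handle to the face $\{s=-1\}$, creating a sphere $z_{t,v}$. Then attach a
$(k+1)$-handle along a band sum of parallel copies representing
$z_{t+1,v}-2z_{t,v}$. We do this $\Z^2$-equivariantly. All handles with the
same $v$ are attached near one line parallel to the $t$-axis in the interior
of the face. Call the result $V$, and define
\[
 N=\mathrm D(V\times I),\qquad N^\flat=\mathrm D(V_0\times I)\cong\R^n.
\]
We extend $\pi$ equivariantly over the handles and give them depth $-1$. In
both manifolds,
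\[
 \{s\ge0\}=\R^2\times[0,\infty)\times S,\qquad
 S=\mathrm D(I^{n-3})\cong S^{n-3}.
\]
Let $o$ be the corner $0\in I^{n-3}$, and set
\[
 H=\R^2\times[-1,\infty)\times\{o\},\qquad
 \ell_v=\R\times\{v\}\times\{-1\}\times\{o\}\subset H\quad(v\in\Z).
\]
The manifold $N$ arises from $N^\flat$ by replacing disjoint standard tubes
$\R\times D^{n-1}\subset\{s<0\}$ with translates $E_v$ of one manifold
$E=E_0$. After enlarging the tubes along thin strips, we may assume that
$E_v\cap H=\ell_v\subset\partial E_v$.

Let $T$ be the bi-infinite mapping telescope of based maps
$S^k_{t+1}\to S^k_t$ of degree $2$. Let $T'$ be the telescope of based maps
$S^{k'}_t\to S^{k'}_{t+1}$ of degree $\pm2$, with the sign found below. Their
spheres give classes $z_t$ and $y_t$. Both telescopes lie over the $t$-axis
and contain a line $\ell$ of base points.

\begin{lemma}[Topology of the tubes]\label{lem:tube}
There is a $\Z$-equivariant homotopy equivalence $T\cup_\ell T'\to E$,
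relative to $\ell=\ell_0$, under which the meridian sphere of $\partial E$
represents $\pm[z_0,y_0]$. The manifold $N$ is simply connected and one-ended,
and $H_k(N;\Z)\cong\bigoplus_v\Z[\frac12]$.
\end{lemma}

\begin{proof}
Cut $E$ at each integer $t$ by a hypersurface running along the sphere $z_t$.
This cross-section is $S^k\times S^{k'}$ minus a disc, with factors $z_t$ and
$y_t$, so its boundary represents $\pm[z_t,y_t]$.

Before the $(k+1)$-handle is attached, the piece between two consecutive
cross-sections is a boundary connected sum of two copies of
$S^k\times D^{k'+1}$. Their cores are $z_t$ and $z_{t+1}$, and their discs are
bounded by $y_t$ and $y_{t+1}$. The handle performs surgery on a sphere in the
class $z_{t+1}-2z_t$. The resulting piece is simply connected, and its reduced
homology is freely generated by $z_t$ and the meridian of the surgery sphere.
That sphere has intersection numbers $-2$ and $1$ with the two discs. Hence
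$y_{t+1}$ is a meridian, $y_t=\pm2y_{t+1}$, and $z_{t+1}=2z_t$.

By the Hurewicz theorem these relations give an equivariant map
$T\cup_\ell T'\to E$. It is a homotopy equivalence on every piece and every
cross-section. It therefore induces a homotopy equivalence of the quotients by
$\Z$, and so it is an equivariant homotopy equivalence.

The complement of the tubes is homotopy equivalent to a wedge of
$(n-2)$-spheres. Thus $\pi_1(N)=0$ and $H_k(N)=\bigoplus_vH_k(E_v)$. Finally,
$\{s\ge0\}$ is one-ended, and every point of $N$ is joined to it by a path of
bounded length.
\end{proof}

\subsection{The metric and graded maps}
We use two $\Z^2$-invariant length metrics on $N$. They are piecewise smooth,
and on $\{s\ge0\}$ they are
\[
 g_N=\lambda^{-2s}|d\pi|^2+ds^2+\mu^{-2s}g_S,\qquad
 \hat g=\lambda^{-2s}|d\pi|^2+ds^2+g_S,
\]
where $g_S$ is the piecewise flat metric of $S$. Rounding corners identifies
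$N$ with the smooth manifold $\partial(V\times D^2)$, and replaces $g_S$ by a
round metric. Hence $g_N$ is bi-Lipschitz equivalent to a complete,
$\Z^2$-invariant, smooth Riemannian metric. It suffices to construct a
quasiregular map to $(N,g_N)$. The metric $\hat g$ is auxiliary, and distances
in $N$ refer to $\hat g$ unless stated otherwise.

For an integer $d\ge1$, let $\varphi_d(x)=\dist(dx,2\Z)$. Define branched
covers $L\colon S\to S$ and $\Delta_d\colon N\to N$ by
\begin{align*}
 L(x,\pm)&=\big(\varphi_\mu(x_1),\dots,\varphi_\mu(x_{n-3}),\,
   \pm(-1)^{\sum\lfloor\mu x_i\rfloor}\big),\\
 \Delta_d(\xi,x,\pm)&=\big(\xi,\varphi_d(x),\,\pm(-1)^{\lfloor dx\rfloor}\big)
   \qquad(\xi\in V,\ x\in I).
\end{align*}
They preserve orientation and have degrees $b$ and $d$. We let $L$ act on
$\{s\ge0\}$ through the factor $S$. There it commutes with $\Delta_d$ and
fixes $H$ pointwise. Since $L$ multiplies lengths in $S$ by $\mu$,
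\begin{equation}\label{eq:Lattes}
 \begin{gathered}
 L^a\colon(\{s\ge0,\ |s-a|\le c\},\hat g)\longrightarrow(N,g_N)\\
 \text{changes lengths by factors bounded independently of }a.
 \end{gathered}
\end{equation}

The \emph{layers} of $N$ are $N_0=\{s\le1\}$ and $N_j=\{j\le s\le j+1\}$ for
$j\ge1$. Dilations of the label identify the layers with $j\ge1$
isometrically. An object is \emph{periodic} if it is invariant under these
identifications and, on $N_j$, under translation by $\lambda^{j+1}\Z^2$. The
segments $\{\xi\}\times I\times\{\pm\}$ are \emph{vertical}. A periodic
polyhedron is \emph{thin} if it meets each vertical segment in a finite set.

A \emph{graded map} $f\colon X\to N$ consists of a locally finite closed cover
$X=\bigcup_jX_j$, in which only consecutive members meet, and maps
$f_j\colon X_j\to N_j$ such that
\[
 f_{j-1}=L\circ f_j\quad\text{on }X_{j-1}\cap X_j.
\]
The maps $L^j\circ f_j$ then fit together to an ordinary map. Every map into
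$H\cup\{s\le0\}$ is a graded map.

A triangulation is \emph{uniform} if its vertex degrees are bounded and its
simplices are uniformly bi-Lipschitz to unit simplices. Abstract complexes
carry the path metric with unit simplices. A PL map has \emph{finite type} if
only finitely many restrictions to simplices of a uniform triangulation occur,
up to isomorphism in the source and the above symmetries in the target. An
$n$-simplex is \emph{positive} or \emph{negative} if it is mapped linearly and
injectively, preserving or reversing orientation. A PL map is positive if all
its $n$-simplices are.

We repeatedly use the following principle. Suppose that an operation is to be
performed at each of a uniformly locally finite family of places, within a
fixed distance of that place. Divide the places into finitely many classes,
with members of one class far apart, and treat the classes in turn. In each
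round only finitely many local situations occur, and we fix one solution for
each. The result again has finite type. This applies, in particular, to
general position and to relative simplicial approximation.

\section{The model map}\label{sec:model}
For $j\ge0$, let $\Q_j$ be the set of cubes of the grid $\lambda^j\Z^m$.
Joining each cube to the cube of $\Q_{j+1}$ containing it gives a forest
$\Gamma^+$. We replace each branching vertex by a trivalent tree. The part of
$\Gamma^+$ leading from $\Q_j$ to $\Q_{j+1}$ has \emph{level} $j$.

A second forest $\Gamma^-$ is obtained by merging the unit cubes in pairs,
along the coordinate directions in cyclic order. Its vertices are dyadic
boxes, and a box of volume $2^h$ has \emph{height} $h$. The part of $\Gamma^-$
from the cubes of side $\lambda^{10i}$ up to, but excluding, those of side
$\lambda^{10(i+1)}$ has \emph{level} $i$.

Let $\Gamma$ be the union of $\Gamma^+$ and $\Gamma^-$ along their leaves
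$\Q_0$. Let $\mathbf y\colon\Gamma\to\R^m$ send each vertex to the centre of
its box and be linear on edges. Put
\[
 \K=\R^2\times\Gamma=\K^+\cup\K^-.
\]
We triangulate $\K$ with vertex degrees at most $C_*$. On $\K^-$ the label
mesh is $1$, and an edge of level $i\ge4$ is cut into segments whose
$\mathbf y$-images have length $\lambda^{i-3}$. On level $j$ of $\K^+$ the
label mesh increases from $\lambda^j$ to $\lambda^{j+1}$ by successive
doublings.

Let $U=U^+\cup U^-$ be the product of $\R^2$ with a regular neighborhood of
$\Gamma$ in $\R^{n-2}$, triangulated compatibly with degrees at most $C_*$.
Its points inherit a label $\pi$, a level and, in $U^-$, a height $h$. Let
$U_1$ be the union of $U^+$ and $\{h\le1\}$. By adding an outer collar to $U$,
we regard $U_1$ as a subset of its interior.

\begin{proposition}[The model]\label{prop:model}
There are disjoint subpolyhedra $Z,Z'\subset\{h\ge1\}$ of dimension at most
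$n-k$, a thin polyhedron $\Theta\supset H$, and a graded map $f$ of finite
type, defined on a regular neighborhood $U_Y$ of $Y=U_1\cup Z\cup Z'$, with
the following properties. Put $\pi_Y=\pi+(h-1,0)$ on $Z$, and $\pi_Y=\pi$ on
the rest of $Y$.
\begin{enumerate}
\item[(1)] Every $n$-simplex is positive or is mapped into $\Theta$. Outside
$U^+$, the values lie in $H\cup(\Theta\cap\{s\le0\})$. Moreover,
$f(\partial U_Y)\subset H$.
\item[(2)] If $x\in U^+$ has level $j$, then $f(x)$ is at bounded distance
from the point of $H$ with label $\pi(x)$ and depth $j$. If $x\in Y\cap U^-$,
the same holds with label $\pi_Y(x)$ and depth $0$.
\item[(3)] For each $q\in\Q_{j+1}$, the image under $f_j$ of the part of $U^+$
over $q$ and the edges to its children is $N_j$.
\item[(4)] $Z$ and $Z'$ are subcomplexes of a subdivision that cuts each
simplex of $U^-$ into at most $C_*$ simplices.
\end{enumerate}
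\end{proposition}

\begin{proof}
\step{1}{sheets in the end}
The cone of $L$ is a branched cover $D^{n-2}\to D^{n-2}$. Remove a small
evenly covered ball and its $b$ preimages. We obtain a branched cover
$P\to[0,1]\times S$, which is $L$ on one boundary sphere of $P$ and the
identity on the other $b$. Choose the product structure so that
$[0,1]\times\{o\}$ runs radially from the small ball to the cone point, and
then radially to $o$. The $b$ lifts of the first segment and the ray through
$o$ form a tree in $P$. The complement of an open regular neighborhood of this
tree is a ball meeting each boundary sphere in a disc.

For each $q\in\Q_{j+1}$, take a copy of $\R^2\times P$ over
$\{j\le s\le j+1\}$. For each leaf, take a copy of $N^\flat\cap\{s\le0\}$.
Glue the outer boundary of each piece to an inner boundary of its parent. This
gives a graded map to $N^\flat$. The products of the trees with $\R^2$,
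continued by $H$ in the leaves, form a polyhedron that is mapped into $H$. The
complement of an open regular neighborhood of this polyhedron is a copy of
$U^+$. Collapsing the neighborhood gives a map of $U^+$ onto the glued
manifold, and each $n$-simplex is positive or degenerate.

\step{2}{covering the tubes}
In a leaf, we remove instead a regular neighborhood of the union of $H$ and
the tubes. Each standard tube collapses to $\ell_v$, so the complement is the
same manifold. It now maps onto the closure of the complement of
$\bigcup E_v$ in $N\cap\{s\le0\}$. Its boundary contains sets $\R\times D_v$,
with $D_v$ an $(n-2)$-disc, that map with degree one onto $\partial E_v$
relative to $\ell_v$. The remaining boundary of $U^+$ maps into $H$. We may
take $D_v$ to be the product of $[v-\frac13,v+\frac13]$ with the disc along
which the neighborhood of $\Gamma^-$ is attached.

Choose a spanning tree in the dual graph of a triangulation of $E/\Z$, rooted
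at a boundary face that is covered once. Glue the $n$-simplices of each $E_v$
to the source, one at a time along this tree. This preserves the
homeomorphism type of the source and extends the map positively over $E_v$.
The new boundary values lie in the spine onto which $E_v$ collapses along the
same tree. By Lemma~\ref{lem:tube}, a periodic homotopy in the spine deforms
them to the image of a periodic family
\[
 \rho\colon\R\times(D^{n-2},\partial D^{n-2})\longrightarrow
 (T\cup_\ell T',\ell)
\]
representing $\pm[z_0,y_0]$. We use this homotopy over $0\le h\le\frac12$.
From now on the telescopes are mapped into the spines.

\step{3}{doubling the Whitehead product}
Let $W=(T/\ell)\vee(T'/\ell)$, and let $W_c(t)$ be its part over $[t-c,t+c]$,
for integers $c,t$. Let $\rho_h$ be the family $\rho$, regarded in $W$ and
followed by the translation of $T$ by $h$, with $T'$ kept fixed. Since
$z_{t+1}=2z_t$, the families $\rho_0+\rho_0$ and $\rho_1$ represent the same
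element of $\pi_{n-2}(W)$. We claim that they are joined by a homotopy of
finite type whose values at parameter $t$ lie over a bounded neighborhood of
$t$.

Each $W_c(t)$ is homotopy equivalent to $S^k\vee S^{k'}$. By Hilton's
theorem~\cite{Hi}, its $(n-1)$st homotopy group is
\[
 \pi_{n-1}(S^k)\oplus\pi_{n-1}(S^{k'})\oplus\pi_{n-1}(S^{n-2}).
\]
This group is finite, since $k'-k\in\{2,3\}$ implies
$n-1\notin\{2k-1,2k'-1\}$. Its order does not depend on $c$, so
$\pi_{n-1}(W)$ is finite too. For large $c$, and then large $c'$, the map
$\pi_{n-1}(W_c(0))\to\pi_{n-1}(W)$ is onto, and the kernel of
$\pi_{n-1}(W_{c+1}(0))\to\pi_{n-1}(W)$ dies in $W_{c'}(0)$.

Thus finitely many homotopies in $W_c(0)$ represent all classes of homotopies
in $W$ between the two maps at $t=0$. Translate this list to every integer
$t$. Starting at $t=0$ and moving outward, choose from these lists so that the
obstruction over each interval $[t,t+1]$ vanishes in $\pi_{n-1}(W)$. It then
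vanishes in $W_{c'}(t)$. Up to translation only finitely many extension
problems occur, and the claim follows.

For each $v$, use $\rho_h$ on the cross-sections $\R\times D_v$ over the edges
from height $h$ to height $h+1$. At each vertex of $\Gamma^-$, use the
corresponding translate of the homotopy just constructed. Extend by the base
point. This defines a map from $\{h\ge1\}$ to the wedge of the copies $W_v$ of
$W$. At label $t$ and height $h$, its values in $T$ lie near $t+h$, and its
values in $T'$ lie near $t$.

\step{4}{thin supports}
Remove a small neighborhood of the base point from the wedge. Let $A$ and $A'$
be the preimages of what remains of the copies of $T$ and of $T'$. These sets
are disjoint. Collapsing a neighborhood of $\ell$ onto $\ell$ gives maps from
$A$ and $A'$ to the unreduced telescopes that send their frontiers into the
base lines.

Over every interval, $(T,\ell)$ and $(T',\ell)$ are $(k-1)$-connected. We may
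therefore deform these maps, relative to the frontiers, so that they send a
derived neighborhood of the frontier and the $(k-1)$-skeleton into $\ell$. Let
$Z$ and $Z'$ be the complementary dual skeleta. They have dimension at most
$n-k$, and outside their derived neighborhoods the values lie in $H$. Since
collapsing $\ell$ is a periodic homotopy equivalence, we can interpolate
between $\rho$ and this map over $\frac12\le h\le1$. We extend to $U_Y$ with
values in $H$. Steps 3 and 4 do not involve $\Lambda$, which gives (4).

The images of the degenerate simplices lie in a periodic polyhedron of
dimension less than $n$. We make it thin by general position, keeping $H$
fixed. This is done first on the spheres along which the pieces of Step~1 are
glued, which is consistent because $L$ preserves the vertical direction. It is
then done inside $P$ and inside $\{s<0\}$. Properties (1)--(3) now follow from
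the construction.
\end{proof}

\section{Placing the model in Euclidean space}\label{sec:place}
We place the part of $U$ of level $i$ in $\R^n$ at the scale
$\delta=\Lambda^i$. The sheets must come within bounded distance of every
point of $Z\cup Z'$, with the correct label.

\subsection{Three preliminary lemmas}
\begin{lemma}[General position]\label{lem:gp}
Suppose that each vertex $w$ of a subcomplex of $\K$ is assigned a ball
$B_w\subset\R^n$ of radius $\delta(w)/\Lambda$. Assume that balls of adjacent
vertices are within $C\delta(w)$ of each other, and that a ball of radius
$\Lambda^i$ meets at most $C$ balls of level $i$. Let $\Omega\subset\R^n$ be
such that its intersection with any ball of radius $R$ is covered by
$C\varepsilon^{-0.7n}$ balls of radius $\varepsilon R$, for $0<\varepsilon<1$.
Fix $l\ge1$.

Then the vertices can be placed successively, in any order, at points of
$B_w\cap2^{-C'}\delta(w)\Z^n$ so that every simplex has distance at least
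$c_1\delta$ from $\Omega$, and disjoint simplices whose levels differ by at
most $l$ have distance at least $c_2\delta$. The constant $c_1$ does not
depend on $l$. A partial placement satisfying such bounds can be completed.
\end{lemma}

\begin{proof}
Rescale so that $\delta(w)=1$, and induct on the number of vertices of the
simplices involved. Let $\sigma$ be a simplex already placed, with
$w*\sigma\in\K$.

Suppose that $\dist(\sigma,\Omega)\ge\theta$. The points of $w*\sigma$ whose
$w$-coordinate is at most $c\theta$ remain $\theta/2$ away from $\Omega$. The
positions of $w$ for which one of the other points comes within $\varepsilon$
of $\Omega$ have measure at most $C(\theta)\varepsilon^{0.3n-3}$. For small
$\varepsilon$ this excludes only a small part of $B_w$, which fixes $c_1$.

Next, let $\sigma'$ be a nearby placed simplex with
$\dist(\sigma,\sigma')\ge\theta$. If $w$ is $\varepsilon$ away from the affine
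span of $\sigma\cup\sigma'$, then
$\dist(w*\sigma,\sigma')\ge c\varepsilon\theta$. There are boundedly many such
spans, each of dimension at most $6$, so these conditions also exclude only a
small part of $B_w$. Rounding to a sufficiently fine grid costs a factor $2$
in the bounds.
\end{proof}

\begin{lemma}[Thickening]\label{lem:thick}
There is a constant $C_*$ with the following property. A simplexwise linear
map $\K\to\R^n$ with rational vertices, injective on combinatorial balls of
radius $C_*$, extends to an orientation-preserving PL immersion of $U$. The
extension is linear on a subdivision that cuts each simplex into at most $C_*$
simplices. It embeds the part of $U$ over each star in an arbitrarily thin
neighborhood of the image of that star. Over each simplex it depends only on
the chosen thickness and on the vertices within combinatorial distance $C_*$.
\end{lemma}

\begin{proof}
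Such a map has an immersed regular neighborhood with a triangulation of degree
at most $C_*$. To obtain it, thicken each simplex to a very thin convex
polytope, triangulate the union of the polytopes of neighboring simplices, and
pass to a derived neighborhood. For the product embedding in
$\R^2\times\R^{n-2}$ this gives $U$.

Suppose that two maps differ at only one vertex. Since $\dim\K=3$ and $n\ge8$,
they are locally ambient isotopic relative to the complement of its open star,
by unknotting in the trivial range~\cite{BK}. By uniqueness of regular
neighborhoods, their neighborhoods are PL homeomorphic by a map that is the
identity on $\K$ and away from that star. The number of combinatorial types of
this situation is at most $C_*$. We fix one homeomorphism for each type.

Colour the vertices with $C_*$ colours so that vertices of one colour are far
apart. Starting from the product embedding, move one colour at a time to
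positions with algebraically independent coordinates. Then move one colour at
a time to the given positions. Every intermediate map is locally an embedding.
The composition of the chosen homeomorphisms is the required extension.
\end{proof}

We give $\R^{m+2}=\R^2\times\R^m$ the supremum norm, and again call the first
factor the label. Define a label-preserving map
$\omega\colon\K\to\R^{m+2}$ by $\omega(t,v,p)=(t,v,\mathbf y(p))$ on $\K^+$,
and on $\K^-$ by
\[
 \omega(t,v,p)=\Big(t,\ v,\ \mathbf y(p)+\sum_{j\ge1}\chi_j(p)\lambda^j
 \big(\dist(t,\lambda^j\Z)\,a_j+\dist(v,\lambda^j\Z)\,a_j'\big)\Big).
\]
Here $\chi_j$ equals $1$ on level $j+4$, decreases linearly to $0$ along the
adjacent edges of $\Gamma^-$, and vanishes elsewhere. In terms of the standard
basis, $(a_j,a_j')$ is $(\mathbf e_1+\mathbf e_2,\mathbf e_3+\mathbf e_4)$ for
even $j$, and $(\mathbf e_5+\mathbf e_6,\mathbf e_7+\mathbf e_8)$ for odd $j$.
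The added terms spread nearby labels far apart. Let $\K_i$ be the closure of
level $i$ of $\K^-$.

\begin{lemma}[Spreading]\label{lem:spread}
Let $i\ge5$, and let $\Lambda$ be large.
\begin{enumerate}
\item[(i)] The image of a simplex of $\K_i$ has diameter at most
$C_*\lambda^{i-3}$.
\item[(ii)] A ball of radius $200\lambda^{i+1}$ meets the images of at most
$\lambda^{25}$ simplices of $\K_i$.
\item[(iii)] The images of $\K_i\cap\K_{i+1}$ and $\K_i\cap\K_{i-1}$ are at
distance at least $\lambda^{9i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point of $\K_i$ we have $\chi_{i-4}=1$, and at most one other $\chi_j$ is
nonzero, with $j=i-5$ or $j=i-3$. The sum in the definition of $\omega$ is
smaller than $\lambda^{2i}$, while the edges have length at least
$\lambda^{10i}/2$. This gives (i). It also gives (iii), because the two sets
of centres lie in $\lambda^{10i}\Z^m$ and $\lambda^{10i}(\Z+\frac12)^m$.

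In (ii), $\mathbf y(p)$ is confined to a ball of radius $C_*\lambda^{2i}$.
This ball meets at most $C_*$ edges at each of the $10m\log_2\lambda$ heights.
On one such portion of an edge, replacing the $\chi_j$ by constants changes
$\omega$ by less than $1$. The edge is parallel to a coordinate axis, so its
direction and the four vectors $a_j,a_j'$ are independent. Hence the position
on the edge is determined up to $C_*\lambda^4$ segments, and
$\dist(t,\lambda^{i-4}\Z)$ is determined up to $C_*\lambda^5$. As $t$ ranges
over $C_*\lambda^5$ periods, it lies in $C_*\lambda^{10}$ unit intervals. The
same holds for $v$. The total is at most $C_*\lambda^{24}\log\lambda$.
\end{proof}

\subsection{The multiscale construction}
\begin{proposition}[Placement]\label{prop:place}
For large $\Lambda$, there are a continuous map $e\colon\R^{m+2}\to\R^n$ and
an orientation-preserving PL immersion $\iota\colon U\to\R^n$ with the
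following properties, where $\Xi=e(\R^{m+2})$ and $r=1+\dist(\cdot,\Xi)$.
\begin{enumerate}
\item[(a)] At the scale $\delta$, and relative to a dyadic grid, $\iota$ has
finitely many restrictions to simplices. For $x,x'\in Y$,
\[
 |\iota(x)-\iota(x')|\ge c\,\min\{\delta(x),\delta(x')\}\,\min\{1,d_U(x,x')\}.
\]
\item[(b)] For $x,x'\in\R^{m+2}$, we have
$|\pi(x)-\pi(x')|\le C(1+|e(x)-e(x')|)^\beta$.
\item[(c)] For $1\le R'\le R$, the part of $\Xi$ in a ball of radius $R$ is
covered by $C(R/R')^{0.61n}$ balls of radius $R'$.
\item[(d)] For each $z\in Y\cap U^-$, there is $x\in\R^{m+2}$ with
$|e(x)-\iota(z)|\le C$ and $|\pi(x)-\pi_Y(z)|\le C$.
\item[(e)] If $z\in U^+$ lies over $p\in\K^+$, then
$|\iota(z)-e(\omega(p))|\le C\delta(z)$ and $r(\iota(z))\ge c\,\delta(z)$.
\end{enumerate}
\end{proposition}

\noindent\emph{Strategy of the proof.}
We work from large scales to small ones. At each step, about $\Lambda^{n/2}$
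new points of $Z\cup Z'$ must be visited in each ball, and about
$\Lambda^{0.6n}$ new sheets are available. The ball has volume $\Lambda^n$, so
a random displacement keeps the sheets apart.

\begin{proof}
Fix a large integer $J$ and discard the levels above $J$. All constants will
be independent of $J$.

\step{1}{the induction}
For $i=J,J-1,\dots,5$, we construct a map $e_i\colon\R^{m+2}\to\R^n$. We then
place each vertex $w\in\K^-$ of level $i$ within $\Lambda^{i-1}$ of
$e_i(\omega(w))$, by Lemma~\ref{lem:gp} with $l=1$ and $\Omega=\varnothing$.
Its hypotheses follow from (A) and (B) below and Lemma~\ref{lem:spread}. At
this point Lemma~\ref{lem:thick} determines $\iota$ over level $i+1$. We take
its thickness much smaller than both $\delta/\Lambda$ and the separation given
by Lemma~\ref{lem:gp}.

Let $\Phi_i$ be the union of the images of the simplices of $\K_i$ and of the
simplices of $Z\cup Z'$ of level greater than $i$. We call these simplices the
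\emph{pieces} of $\Phi_i$. A point $z$ of a piece has a level and a label,
given by $\pi$ on $\K_i$ and by $\pi_Y$ on $Z\cup Z'$. It also has a
\emph{source} $\sigma(z)=\omega(p)$, where $p\in\K^-$ is a point under $z$
with $|\iota(p)-z|\le\delta/\Lambda$.

At stage $i$ we measure lengths in $\R^n$ in the unit $\Lambda^i$, and lengths
in $\R^{m+2}$ in the unit $\lambda^i$. We construct a set
$\mathcal F_i\subset\R^{m+2}$ together with $e_i$, and require the following.
\begin{enumerate}
\item[(A)] $e_i$ is $\Lambda^2$-Lipschitz, and $|e_i-e_{i+1}|\le8\Lambda$.
\item[(B)] The preimage under $e_i$ of a ball of radius $20$ is covered by
$\Lambda^{n/10}$ unit balls.
\item[(C)] Each $z\in\Phi_i$ is within $5$ of $e_i(x)$ for some $x$ with the
same label.
\item[(D)] If $x\in\mathcal F_i$, then $e_i(x)$ has distance at least $100$
from $\Phi_{i+1}$, and from $e_i(x')$ whenever $|x-x'|\ge200$. If
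$x\notin\mathcal F_i$, then $e_i(x)$ is within $\Lambda^{1/5}$ of a point of
$\Phi_{i+1}$ whose label is within $2$ of $\pi(x)$.
\item[(E)] If $p\in\K_i$, then $|\iota(p)-e_i(\omega(p))|\le2$ and
$\omega(p)\in\mathcal F_i\cup\mathcal F_{i+1}$. The unit neighborhood of
$\omega(\K_i\cap\K_{i-1})$ lies in $\mathcal F_i$.
\end{enumerate}
We start with the linear inclusion $e_J$, with $\mathcal F_J=\R^{m+2}$ and
$\Phi_{J+1}=\varnothing$.

\step{2}{the pieces are sparse}
Suppose that stages $J,\dots,i$ are complete. Let $z,z'\in\Phi_i$ have levels
$i'\le i''$. We claim that, in absolute units,
\begin{equation}\label{eq:sep}
 |z-z'|\le10\Lambda^{i'}\quad\Longrightarrow\quad
 i''\le i'+1\ \text{ and }\ |\sigma(z)-\sigma(z')|\le200\lambda^{i'+1}.
\end{equation}
By (E), $\sigma(z)\in\mathcal F_j$ for some $j\in\{i',i'+1\}$. Use the units
of stage $j$. By (A) and (E), $z$ is within $9$ of $e_j(\sigma(z))$. If
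$i''>j$, then $z'$ is within $1$ of $\Phi_{j+1}$, contrary to (D). Hence
$i''\le j$, and $z'$ is within $9$ of $e_j(\sigma(z'))$. Now (D) gives
\eqref{eq:sep}.

Combine \eqref{eq:sep} with Lemma~\ref{lem:spread}(ii),
Proposition~\ref{prop:model}(4), and Lemma~\ref{lem:thick}. It follows that a
ball of radius $5\Lambda^i$ meets at most $C_*\lambda^{25}$ pieces of
$\Phi_i$. It is essential here that $C_*$ does not depend on $\Lambda$.

\step{3}{definition of $e_i$}
Suppose that stage $i+1$ is complete, and use the units of stage $i$. In each
piece of $\Phi_{i+1}$, mark its vertices and a maximal $1$-separated set. The
pieces are convex and have dimension at most $n-k$. By Step~2 and
\eqref{eq:const}, a ball of radius $R\in[1,100\Lambda]$ therefore contains at
most
\begin{equation}\label{eq:marks}
 \Lambda^{n/100}R^{n-k}
\end{equation}
marks.

For each mark $z$, we choose a point $x_z$ with the same label and with
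$|e_{i+1}(x_z)-z|\le6\Lambda$. We require these points to be at distance at
least $20$ from one another and from $\omega(\K_i)$. They can be chosen
successively, as follows. The map $e_{i+1}$ is
$(\Lambda^3/\lambda)$-Lipschitz in the present units. Hence (C) provides an
$m$-dimensional cube of radius $\lambda\Lambda^{-2}$ of candidates, with
volume at least $\Lambda^{0.59n}$. By \eqref{eq:marks} and
Lemma~\ref{lem:spread}, at most $\Lambda^{0.52n}$ balls of radius $21$ are
excluded.

Let $\psi_z$ be the $1$-Lipschitz cutoff that equals $1$ on $B(x_z,1)$ and $0$
outside $B(x_z,2)$. Put
\[
 \psi_0=\max\{0,\,1-\dist(\cdot,\omega(\K_i\cap\K_{i+1}))\},\qquad
 \tau=1-\psi_0-\sum_z\psi_z .
\]
The cutoffs have disjoint supports. At the points of $\Z^{m+2}$, choose
independent vectors uniformly in the ball of radius $\Lambda$ in $\R^n$, and
let $\xi$ be their multilinear interpolation. Define
\[
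 e_i=e_{i+1}+\sum_z\psi_z\,(z-e_{i+1})+\tau\xi,\qquad
 \mathcal F_i=\{\tau\ge\Lambda^{-0.9}\}.
\]

Property (A) holds for every $\xi$. We have $e_i=e_{i+1}$ on
$\omega(\K_i\cap\K_{i+1})$, and $\tau=1$ at all points near $\omega(\K_i)$
that are at distance at least $1$ from this set. Together with
Lemma~\ref{lem:spread}(i) and (iii), this gives (E).

Property (E) gives (C) on $\iota(\K_i)$. Every other point of $\Phi_i$ is
within $2$ of a mark $z$. In absolute units their labels differ by at most
$C_*i\log\lambda$, which is less than $\lambda^i$. Since $e_i=z$ on
$B(x_z,1)$, property (C) follows.

If $\tau(x)<1$, then $x$ is within $2$ of some $x_z$, or of $\omega(w)$ for a
vertex $w$ of $\K_i\cap\K_{i+1}$. Let $a(x)$ be the mark $z$ or $\iota(w)$,
respectively. For every $\xi$,
\begin{equation}\label{eq:anchor}
 |e_i(x)-a(x)|\le8\Lambda\tau(x)+2 .
\end{equation}
The points with a given $a(x)$ are covered by $C_*$ unit balls. Inequality
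\eqref{eq:anchor} gives the second half of (D).

\step{4}{choice of $\xi$}
Let $x$ be a point of the net $\Lambda^{-3}\Z^{m+2}$ with
$\tau(x)\ge\frac12\Lambda^{-0.9}$. We consider two kinds of bad events:
\begin{itemize}
\item $|e_i(x)-z|<102$, where $z$ is a mark;
\item $|e_i(x)-e_i(x')|<102$, where $x'$ is a net point with
$\tau(x')\le\tau(x)$ and $|x-x'|\ge3$.
\end{itemize}
Some random vector occurs in $\xi(x)$ with weight at least $2^{-m-2}$, and it
does not occur in $\xi(x')$. Thus each event has probability at most
$C_*(\tau(x)\Lambda)^{-n}$.

We count the events of positive probability that involve a given net point, as
$x$ or as $x'$. First let $\tau(x)<1$, with $\tau(x)$ comparable to a dyadic
number $\theta$. By \eqref{eq:anchor} and \eqref{eq:marks}, there are at most
$C_*\Lambda^{3(m+2)}\Lambda^{n/100}(\theta\Lambda)^{n-k}$ such events. Next
let $\tau(x)=1$. By (A), and by (B) at stage $i+1$, there are at most
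$C_*\Lambda^{3(m+2)}\Lambda^{n/10}\lambda^{m+2}$ such events.

An event shares a random vector only with events that involve one of
$C_*\Lambda^{3(m+2)}$ net points. Summing over $\theta$ and using
\eqref{eq:const}, we find that these events have total probability at most
\[
 C_*\Lambda^{6(m+2)}\big(\Lambda^{n/100-k/10}+\Lambda^{-0.29n}\big).
\]
We now fix $\Lambda$ so large that this is at most $\frac14$. The local
lemma~\cite[Lemma~5.1.1]{AS}, with weights equal to twice the probabilities,
shows that any finite family of bad events can be avoided. The events are open
subsets of a compact product, so all of them can be avoided at once. Passing
to the net changes $e_i$ by at most $\Lambda^{-1}$, and the first half of (D)
follows.

Consider the preimage of a ball of radius $20$. Its points in $\mathcal F_i$
are within $200$ of one another. For its other points, $a(x)$ lies in a ball
of radius $C_*\Lambda^{1/10}$. By \eqref{eq:marks}, they are covered by
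$C_*\Lambda^{n/100+(n-k)/10}\le\Lambda^{0.07n}$ unit balls. This proves (B)
and completes the induction.

\step{5}{the remaining vertices}
Return to absolute units and set $e=e_5$. By (A), $|e-e_i|\le9\Lambda^i$.
Hence $e$ maps sets of diameter $\lambda^i$ to sets of diameter at most
$C\Lambda^i$. By (B), the preimage of a ball of radius $\Lambda^i$ is covered
by $C$ balls of radius $\lambda^i$. Together with \eqref{eq:const}, these
facts give (c) at scales up to $\Lambda^J$.

Choose a uniformly discrete set at bounded Hausdorff distance from $\Xi$ and
at positive distance from $\iota(\K_5)$. Let $\Omega$ be its union with the
images of the parts of $Z\cup Z'$ of level at least $6$. By (c), (C), and
Step~2, it satisfies the covering hypothesis of Lemma~\ref{lem:gp}. The set
$\iota(\K_5\cap\K_4)$ has positive distance from $\Omega$, by \eqref{eq:sep}
and the choices in Step~1.

Use Lemma~\ref{lem:gp} to place the vertices $w$ of $\K^+$, and those of
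$\K^-$ of level less than $5$, near $e(\omega(w))$. We keep the new simplices
away from $\Omega$, and from the simplices of $\K_5$ disjoint from them. A
simplex of $\K^+$ of level $j$ then lies where $r$ is comparable to
$\Lambda^j$, with constants independent of $l$. We take $l$ so large that new
simplices whose levels differ by more than $l$ are separated for this reason.
Complete $\iota$ by Lemma~\ref{lem:thick}, with sufficiently small thickness.

Now (e) holds. Property (a) follows from Lemma~\ref{lem:gp} and
\eqref{eq:sep}. Property (d) follows from (C) at stage $5$ for levels at least
$6$. For the lower levels, we take $x$ to be the source.

\step{6}{labels and the limit}
To prove (b), suppose that $|e(x)-e(x')|\le\Lambda^i$, where $5\le i\le J$.
Then $|e_i(x)-e_i(x')|\le19\Lambda^i$. If $x$ or $x'$ lies in $\mathcal F_i$,
then $|x-x'|\le200\lambda^i$ by (D).

Otherwise, (D) gives points $z,z'\in\Phi_{i+1}$ with
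$|z-z'|\le\Lambda^{i+1}$, whose labels are within $2\lambda^i$ of those of $x$
and $x'$. Let $i'$ be the smaller of their levels. If $i'\le i+C$, their
labels differ by at most $C'\lambda^i$, by \eqref{eq:sep}. If $i'>i+C$ and $C$
is large, then (a) shows that $z$ and $z'$ come from very close points of
$U$. These points both lie in $Z$ or both lie in $Z'$, so their labels differ
by a bounded amount. In all cases $|\pi(x)-\pi(x')|\le C\lambda^i$, which is
(b).

Finally, let $J\to\infty$. Translate by integer vectors so that $e(0)$ stays
bounded. Along a subsequence, the maps $e$ converge locally uniformly, and the
dyadic grids and the maps $\iota$ stabilize on bounded sets. The point $x$ in
(d) stays within $C\lambda^{i+1}$ of the source of a point $z$ of level $i$,
because Step~3 moves it by at most $2\lambda^{j+1}\Lambda^{-2}$ at stage $j$.
Hence (a)--(e) pass to the limit.
\end{proof}

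\subsection{A map with dense sheets}
Let $M$ denote $\R^n$ with the conformal length element $|dx|/r(x)$. Dyadic
cubes of side comparable to $r$ give a uniform triangulation of $M$. By (a)
and (e), we can refine it uniformly so that $\iota$ is simplicial on a uniform
subdivision of $U^+$.

\begin{proposition}[Dense sheets]\label{prop:dense}
There is a graded map $g\colon M\to N$ of finite type such that:
\begin{enumerate}
\item[(i)] every $n$-simplex is positive or is mapped into the thin polyhedron
$\Theta$;
\item[(ii)] for every $R_0$ there is $R$ such that, if $x\in M_j$ and
$y\in N_j$ is within $R_0$ of $g_j(x)$, then $y$ has a preimage under $g_j$
within distance $R$ of $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $Y$ is a full subcomplex and that $U_Y$ is the set where
the barycentric coordinates off $Y$ sum to at most $\frac12$. Give weight $1$
to the vertices of $Y$. Give each other vertex $w$ the weight $1/c$ if it lies
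over $\K^+$, and $\delta(w)/c$ otherwise. Multiplying barycentric coordinates
by the weights and renormalizing defines a homeomorphism $\kappa$ of $U$ that
fixes $Y$. On each simplex, its Lipschitz constant is at most $C$ times the
largest weight.

The set $\Sigma=\iota(\kappa^{-1}(U_Y))$ lies within $M$-distance $Cc$ of
$\iota(Y)$. For small $c$, properties (a), (d) and (e) show that $\iota$ is
injective on $\kappa^{-1}(U_Y)$. They also show that
$g=f\circ\kappa\circ\iota^{-1}$ is uniformly locally Lipschitz on $\Sigma$ in
the metric of $M$.

For $x\in M$, choose $\hat x\in\R^{m+2}$ with $|e(\hat x)-x|\le r(x)$. Let
$\eta(x)\in H$ have label $\pi(\hat x)$ and depth $\log_\Lambda r(x)$. Since
$r^\beta=\lambda^{\log_\Lambda r}$, property (b) shows that $\eta$ maps unit
balls of $M$ to sets of bounded diameter. On $\Sigma$, the maps $g$ and $\eta$
are at bounded distance, by (b), (d), (e) and
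Proposition~\ref{prop:model}(2).

We have $g(\partial\Sigma)\subset H$, and $H$ is convex in the coordinates
$(\pi,s)$. Local Lipschitz extension and a partition of unity therefore extend
$g$ over $M\setminus\Sigma$, with values in $H$ and at bounded distance from
$\eta$. Outside $\iota(U^+)$, apply relative simplicial approximation with
values in $H\cup(\Theta\cap\{s\le0\})$. The result has finite type and
satisfies (i).

For (ii), note that $r(x)$ is comparable to $\Lambda^j$. Let $q\in\Q_{j+1}$
contain the $\R^m$-coordinate of $\hat x$. By Proposition~\ref{prop:model}(3),
$y$ has a preimage $x'$ in the image of the part of $U^+$ over $q$ and its
children. Its label in $U$ is within $C\lambda^j$ of $\pi(\hat x)$. By (e) and
Step~5 above, $|x-x'|\le C\Lambda^j$ and $r(x')\ge c\Lambda^j$. By (c) and the
first argument in the proof of Lemma~\ref{lem:gp}, $x$ and $x'$ are joined by
two segments of length at most $C\Lambda^j$ on which $r\ge c\Lambda^j$. Their
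distance in $M$ is therefore bounded.
\end{proof}

\section{From dense sheets to branched covers}\label{sec:folds}
We shall remove negative simplices at the cost of adding $1$-handles to the
domain. The first lemma allows us to cancel these handles afterwards.

\begin{lemma}[Surgery of positive maps]\label{lem:surgery}
Let $F\colon X\to X'$ be a positive simplicial map of oriented $n$-manifolds.
Let $x_0$ lie over the interior of an $n$-simplex. Let $\gamma$ be a loop at
$x_0$, and let $\alpha_1,\alpha_2$ join $x_0$ to two further distinct points
of its fibre. Assume that the three image loops are null-homotopic.

Then surgery on some framed circle homotopic to $\gamma$ yields a manifold
with a positive PL map to $X'$. All changes take place in an arbitrarily small
neighborhood of a finite graph, which may be perturbed off any given graph.
\end{lemma}

\begin{proof}
The map $F$ is a covering over the complement of the $(n-2)$-skeleton. In this
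complement, write the three image loops as products of \emph{lassos}. A lasso
follows a stem towards an $(n-2)$-simplex, encircles it, and returns. We take
the stems to end at distinct points. Let $\mathcal X$ be the finite set of
fibre points visited by the three lifted products. The graph in the statement
consists of the lifts of all stems from all points of $\mathcal X$.

Consider one lifted lasso in these products. If it encircles an unbranched
point, it is null-homotopic and we omit it. Otherwise it joins two adjacent
sheets at a point near which $F$ is the join of $z\mapsto z^p$ on $D^2$ with
the identity of $S^{n-3}$. Replace $z^p$ by a PL branched cover with the same
boundary values, having one simple branch point between these two sheets and
all remaining branching over the centre. This corresponds to writing a
$p$-cycle as a transposition times a $(p-1)$-cycle. Put the new simple branch
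value on the stem, and shorten the lasso so that it encircles only that value.

Call a homotopy class $a$ of paths from $x$ to $x'\ne x$ in $\mathcal X$
\emph{simple} if some lasso around a simple branch value lifts to $a$ at $x$,
to $a^{-1}$ at $x'$, and to null-homotopic loops at the other points of
$\mathcal X$. After the modifications, $\gamma,\alpha_1,\alpha_2$ are products
of simple classes.

Suppose that $a\colon x\to x'$ and $a'\colon x'\to x''$ are simple, with
lassos $\nu$ and $\nu'$, and that $x''\ne x$. Then $aa'$ is simple, with lasso
$\nu'\nu\nu'^{-1}$. Suppose next that $a_1,a_2,a_3$ are simple and run
alternately between $x$ and $x'$. Since $\mathcal X$ has at least three points
and is connected by simple classes, there is a simple class $a_4$ from $x'$ to
a third point. The preceding rule, applied four times, shows that
\[
 a_1a_2a_3=(a_1a_4)\big((a_4^{-1}a_2)a_3\big)
\]
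is simple. By induction on length, every product of simple classes with
distinct endpoints is simple.

Let $a$ be a simple class starting at $x_0$. Then $\gamma a$ is simple too.
The two stems form a path between two simple branch values, which we perturb
to an embedded arc. Its two distinguished lifts form an embedded circle
homotopic to $(\gamma a)a^{-1}=\gamma$. On a regular neighborhood
$S^1\times D^{n-1}$ of this circle, the map is the double cover of a ball
branched along two parallel discs $S^0\times D^{n-2}$. Replace it by the double
cover branched along the tube $D^1\times S^{n-3}$ with the same boundary. The
new total space is $D^2\times S^{n-2}$, and the boundary map is unchanged. This
is the required surgery.
\end{proof}

\begin{theorem}[Removing the folds]\label{thm:folds}
If a graded map $g\colon M\to N$ of finite type satisfies \textup{(i)} and
\textup{(ii)} of Proposition~\ref{prop:dense}, then there is a nonconstant
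quasiregular map $\R^n\to(N,g_N)$.
\end{theorem}

\noindent\emph{Strategy of the proof.}
After a perturbation, the negative simplices map close to $\Theta$. Composing
with $\Delta_d$ multiplies the number of positive sheets by $d$, but
multiplies the number of negative ones by only a small fraction of $d$. Each
negative piece can then be paired with a positive copy of its own.

\begin{proof}
\step{1}{perturbation}
Enlarge $\Theta$ on the boundaries of the layers so that its part in the
bottom of $N_j$ is the $L$-preimage of its part in the top of $N_{j-1}$. It
remains thin. Choose periodic triangulations, linear for the product structure
of $V\times I$, in which $g$ and these maps $L$ are simplicial and $\Theta$ is
full. Let $\chi$ be the simplicial function that is $0$ on $\Theta$ and $1$ at
the other vertices.

We may assume that each $n$-simplex belongs to only one $M_j$. Perturb $g$ to
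a nondegenerate graded map $g'$ of finite type, keeping it fixed on the
positive simplices. We do this first on $M_{j-1}\cap M_j$, with values in the
bottom of $N_j$, and then on each $M_j$. The perturbation is so small that all
changed simplices, and hence all negative ones, map into $\{\chi<\frac12\}$.

For small $\varepsilon$, let $\psi$ be the PL homeomorphism of each layer that
moves the derived vertices on $\{\chi=\frac12\}$ along join lines to
$\{\chi=\varepsilon\}$. It preserves simplices and commutes with $L$, so
$\psi g'$ is graded. The subdivision on which $\psi g'$ is linear does not
depend on $\varepsilon$. Let $R_0$ exceed the diameters of the fibres of
$N\to V$ by several mesh sizes, and take $R$ from (ii).

\step{2}{dilution}
Let $\vartheta>0$ be small. Since $\Theta$ is thin and periodic, compactness
gives $\varepsilon$ such that $\{\chi\le2\varepsilon\}$ meets each vertical
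segment in boundedly many intervals of total length at most $\vartheta$. A
fibre of $\Delta_d$ has one point over each interval $[l/d,(l+1)/d]$. Hence,
for large $d$, every fibre has at most $4\vartheta d$ points in
$\{\chi\le2\varepsilon\}$. It also has at least $d/5$ points outside this set
whose $I$-coordinates are $1/d$-separated.

For $a\ge0$, define
\[
 F^{(a)}=\Delta_d\circ L^{j-a}\circ\psi\circ g_j'\quad\text{on }M_j,\qquad
 j\ge a.
\]
These maps are continuous, $F^{(0)}$ is defined on all of $M$, and
$F^{(0)}=L^a\circ F^{(a)}$ where both are defined. Each later change near
$M_j$ is made to some $F^{(a)}$ with $j-a$ bounded, and is carried to smaller
indices by $L$. The maps with larger indices are discarded there. In Steps~2
and~3 we use $a=\max\{j-1,0\}$.

Cut the target into simplices of bounded shape and of very small diameter
$\zeta$. Pulling these back cuts the negative simplices into convex cells,
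each embedded by $F^{(a)}$. For every such cell $\sigma$, choose PL balls
$B_\sigma$ and $B_\sigma^+$ with
\[
 F^{(a)}(\sigma)\subset\operatorname{int}B_\sigma,\qquad
 B_\sigma\subset\operatorname{int}B^+_\sigma,\qquad
 \operatorname{diam}B_\sigma^+\le C\zeta .
\]
Say that two cells \emph{compete} if they are within $3R$ of each other, lie
in the same or adjacent layers, and their balls $B^+$ meet after passing to
the smaller index $a$.

If $\zeta$ is small enough, the cells competing with $\sigma$ are mapped by
$\psi g'$ close to the points of $\{\chi\le2\varepsilon\}$ in at most $3b^2$
fibres of $\Delta_d$. For each such point, each simplex of $\psi g'$
contributes boundedly many cells. Thus $\sigma$ has at most $C_1\vartheta d$
competitors, where $C_1$ is independent of $\vartheta$, $\varepsilon$, $d$
and $\zeta$. We choose these four parameters in this order, with
$C_1\vartheta<\frac1{100}$.

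\step{3}{cutting and pasting}
Let $x\in\sigma\subset M_j$. Take the $d/5$ separated points outside
$\{\chi\le2\varepsilon\}$ in the fibre of $\Delta_d$ through $\psi g_j'(x)$.
By (ii), they have preimages under $\psi g_j'$ within distance $R$ of $x$.
Consider the components of $(F^{(a)})^{-1}(B_\sigma^+)$ through these
preimages. The map is nondegenerate and of finite type. For small $\zeta$,
these components are therefore disjoint from the negative cells, and are much
smaller than their mutual distances. Each maps onto $B_\sigma^+$.

A component belonging to another cell can meet at most one of them, and only
if that cell competes with $\sigma$. We can therefore assign three components
to each $\sigma$ so that all assigned components are disjoint. On the first
component, postcompose with a PL homeomorphism of $B_\sigma^+$ that fixes the
boundary and expands a small evenly covered ball onto $B_\sigma$. This
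component now contains a ball $Q_\sigma$ mapped positively and
homeomorphically onto $B_\sigma$.

Next redefine the map inside $\sigma$. Send a collar of $\partial\sigma$
positively onto the annulus between $F^{(a)}(\partial\sigma)$ and
$\partial B_\sigma$. Send the remaining ball $P_\sigma$ negatively onto
$B_\sigma$. The balls $P_\sigma$ and $Q_\sigma$ are pairwise disjoint, and the
map is positive outside $\bigcup P_\sigma$.

Remove the interiors of all these balls, and glue $\partial P_\sigma$ to
$\partial Q_\sigma$ by identifying points with the same image. We obtain an
oriented manifold $M'$, which is $M$ with one $1$-handle for each $\sigma$.
The induced maps $F^{(a)}$ on $M'$ are positive. They have finite type
wherever the depth exceeds $a$ by a bounded amount.

\step{4}{restoring the domain}
Choose disjoint circles $\gamma_\sigma\subset M'$ of bounded diameter, such
that $\gamma_\sigma$ crosses $\partial Q_\sigma$ once and misses the other
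gluing spheres. Base $\gamma_\sigma$ near $\partial Q_\sigma$. The two unused
components supply two further points of its fibre, joined to the base point by
paths of bounded length.

By periodicity and simple connectivity, the three image loops are
null-homotopic in a region of bounded diameter. After lowering $a$ by a
bounded amount, $F^{(a)}$ is defined on the full preimage of this region, and
Lemma~\ref{lem:surgery} applies. Up to symmetry only finitely many image loops
occur. Hence the stems, their lifts, and the lifted homotopies have bounded
size. We make the graphs for different $\sigma$ disjoint by general position,
and perform all the surgeries. This gives a manifold $M''$ with positive maps
$F^{(a)}$.

Each surgery circle is joined to $\gamma_\sigma$ by a homotopy of bounded
diameter. By general position, these homotopies can be taken to be disjoint
embedded annuli. Thus, up to a homeomorphism of finite type, $M''$ is obtained
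from $M'$ by surgery on the $\gamma_\sigma$. Whatever the framing, this
surgery cancels the corresponding $1$-handle: a regular neighborhood of
$\gamma_\sigma\cup\partial Q_\sigma$ becomes a ball. The corresponding subset
of $M$ is a regular neighborhood of two balls joined by an arc, which is also
a ball. Hence there is an orientation-preserving PL homeomorphism $M\to M''$
of finite type.

Let $F\colon M\to N$ be its composition with $F^{(0)}$. On each simplex of a
uniform triangulation, $F$ is one of finitely many positive PL maps, followed
by $L^a$, where $a$ differs from the depth by a bounded amount. By
\eqref{eq:Lattes}, the singular values of $DF\colon TM\to(TN,g_N)$ are bounded
above and below almost everywhere, and $\det DF>0$. The map $F$ is locally
Lipschitz, and the metric of $M$ is conformally Euclidean. Therefore $F$ is a
nonconstant quasiregular map of $\R^n$.
\end{proof}

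\begin{proof}[Proof of Theorem~\ref{thm:A}]
Lemma~\ref{lem:tube} gives the topology of $N$.
Proposition~\ref{prop:dense} and Theorem~\ref{thm:folds} give a nonconstant
quasiregular map to $(N,g_N)$. It remains quasiregular for the bi-Lipschitz
equivalent complete smooth metric of Section~\ref{sec:target}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
The group $\Z^2$ acts freely, properly and isometrically on $N$, so $N/\Z^2$
is quasiregularly elliptic with universal cover $N$. It is the union of a
compact set and the end $T^2\times[0,\infty)\times S^{n-3}$. The volume of
this end is a constant multiple of
$\int_0^\infty\lambda^{-2s}b^{-s}\,ds<\infty$.
\end{proof}

Our argument uses the large dimension essentially, in
Proposition~\ref{prop:place}, and it leaves the following question open.

\begin{question}
What is the least $n$ for which a quasiregularly elliptic $n$-manifold can
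have an infinite Betti number?
\end{question}

\end{document}
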